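\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem-a}{Theorem A}
\newtheorem*{theorem-b}{Theorem B}
\newtheorem*{theorem-c}{Theorem C}
\newtheorem*{theorem-d}{Theorem D}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\st}{{}^{*}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\acl}{acl}
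\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[$F$-sets and Unlikely Intersections]{$F$-sets and Unlikely Intersections on Semiabelian Varieties over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We formulate and prove a Zilber-Pink theorem for all semiabelian varieties defined over finite fields. The subgroups responsible for the atypical intersections with a given subvariety need not be finite in number, but they are cut out by the endomorphisms in a sum of finitely many Frobenius orbits. Masser's conjecture on curves in multiplicative groups of positive characteristic follows.
\end{abstract}

\maketitle

\section{Introduction}

The Zilber-Pink conjecture \cite{Zil,BMZ,Pink} predicts that if $V$ is a subvariety of a complex semiabelian variety $G$, then finitely many proper algebraic subgroups account for all those intersections of $V$ with algebraic subgroups whose dimension is larger than expected. It contains the Mordell-Lang conjecture as a special case. In characteristic $p$ the prediction is wrong. Suppose that $G$ is defined over $\FF_q$, with Frobenius endomorphism $F$. Every point of $G(\Fp)$ is torsion, so one must at least allow arbitrary torsion translates of the subgroups. Even this is not enough. If $\dim G\geq 2$ and $X\subset G$ is a curve over $\FF_q$ lying in no proper coset, then $X\times X$ meets the graph of every $F^n$ in a curve. These curves do not all lie in translates of finitely many proper subgroups.

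The same obstruction affects the Mordell-Lang problem. Hrushovski \cite{Hru96} showed that it arises only from varieties over finite fields. For these, Moosa and Scanlon \cite{MS} found the correct statement: the intersection of a subvariety with a finitely generated $\ZZ[F]$-module is built from subgroups and from sums of finitely many Frobenius orbits. Their theorem has been extended to other groups of points \cite{Ghi,GM}, and effective results of the same shape are known \cite{Der,DM,BGM}.

Much less has been known about unlikely intersections. Masser \cite{Mas} stated a conjecture for curves in $\Gm^n$ in characteristic $p$, under a hypothesis that excludes the Frobenius, and proved it for $n=3$ and for some lines. An additive analogue is treated in \cite{BM}. In characteristic zero one has, among other results, the case of curves \cite{Mau,HP} and the ``weak CIT'' for cosets \cite{Zil,BMZ,Kir}, and a proof for abelian varieties over $\overline{\QQ}$ has recently been announced \cite{OAI}. The example above shows that even the weak CIT fails in characteristic $p$.

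In this paper we show that sums of Frobenius orbits are the only correction needed, provided that they are taken in the module $\End(G)$. For any subvariety $V\subset G$, of any dimension and over any field, there are $\varphi_1,\dots,\varphi_N\in\End(G)$ such that the atypical intersections with $V$ are all accounted for by the kernels of the endomorphisms
$$F^{n_1}\varphi_1+\cdots+F^{n_N}\varphi_N .$$
For a torus this says that the relevant monomial relations can be chosen so that each exponent is a sum of boundedly many terms $\pm p^n$. We also obtain a uniform version for cosets, which replaces the weak CIT, and a non-density theorem in all dimensions which contains Masser's conjecture.

Although the results are geometric, the work is done in an ultrapower, where the nonstandard powers of $F$ form a group of commuting field automorphisms. We prove an inequality of Schanuel type (Theorem~\ref{main}) comparing all linear relations on a point with those that are sums of finitely many powers of $F$. The argument of Ax \cite{Ax} controls the lowest order terms of the $F$-adic expansions involved. The main difficulty is that these expansions can be infinite, and we must show that their tails satisfy no algebraic relations. As in \cite{MS}, this ultimately rests on a variety having finite stabiliser. Two tools are modelled on ergodic theory: Pinsker's formula for entropy (Lemma~\ref{pinsker}), and the homoclinic points of \cite{LS} (Lemma~\ref{local}).

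\section{Set-Up and Statement of Results}

Fix a semiabelian variety $G$ over $\FF_q$, of characteristic $p$, and let $F\in\End(G)$ be its Frobenius. Here $\End(G)$ is the ring of endomorphisms over $\Fp$. Fix algebraically closed fields $\FF_q\subset k_0\subseteq\cU$. Subvarieties are closed and defined over $\cU$, and algebraic subgroups are reduced.

\begin{definition}
For $\varphi_1,\dots,\varphi_N\in\End(G)$ put
$$S(\varphi_1,\dots,\varphi_N)=\Big\{\sum_{j=1}^NF^{n_j}\varphi_j\ :\ n_j\in\NN\cup\{-\infty\}\Big\},$$
where $F^{-\infty}=0$. In the language of \cite{MS} this is a basic groupless $F$-set in $\End(G)$. We simply call it an \emph{$F$-set}.
\end{definition}

\begin{definition}
A \emph{$k_0$-coset} is a translate of a connected algebraic subgroup by a point of $G(k_0)$. For an irreducible subvariety $Y\subseteq G$, let $\langle Y\rangle$ be the smallest $k_0$-coset containing $Y$, and let $H_Y$ be the subgroup of which it is a translate. The \emph{defect} of $Y$ is $\delta(Y)=\dim\langle Y\rangle-\dim Y$. We say that $Y\subseteq V$ is \emph{optimal} for $V$ if $\delta(Y')>\delta(Y)$ for all irreducible $Y'$ with $Y\subsetneq Y'\subseteq V$.
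\end{definition}

The terminology is that of \cite{HP}. An optimal $Y$ is a component of $V\cap\langle Y\rangle$. When $k_0=\Fp$ the $k_0$-cosets are the torsion cosets, and in characteristic zero the Zilber-Pink conjecture is the assertion that there are only finitely many optimal subvarieties with respect to torsion cosets. When $k_0=\cU$ all cosets are allowed, as in the weak CIT.

Our main result is the following (it is part of Theorem~\ref{zp}).

\begin{theorem-a}
For every subvariety $V\subseteq G$ there is an $F$-set $S\subset\End(G)$ with the following property. If $Y$ is optimal for $V$, then $H_Y$ is the identity component of $\ker\varphi$ for some $\varphi\in S$. In particular, $Y$ is a component of $V\cap(c+\ker\varphi)$ for some $c\in G(k_0)$.
\end{theorem-a}

\begin{remark}
Zilber's formulation follows. Let $V$ be irreducible, and let $Y$ be a component of its intersection with a $k_0$-coset $T$ such that $\dim Y>\dim V+\dim T-\dim G$. Then $Y$ lies in an optimal $Y'$ with $\delta(Y')\leq\delta(Y)<\dim G-\dim V$, so that $\langle Y'\rangle\neq G$. Hence $Y\subseteq c+\ker\varphi$ for some $c\in G(k_0)$ and some nonzero $\varphi\in S$.
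\end{remark}

\begin{example}
Let $V\subset\Gm^4$ be given by $x_1+x_2=x_3+x_4=1$, and let $Y_n\subset V$ be the curve $x_3=x_1^{q^n}$. Then $\delta(Y_n)=1$ and $\delta(V)=2$, so $Y_n$ is optimal. The group $H_{Y_n}$ is defined by $x_3x_1^{-q^n}=x_4x_2^{-q^n}=1$. Thus $S$ cannot be taken finite.
\end{example}

\begin{example}
Take $k_0=\Fp$, a subvariety $X\subseteq G$, and a tuple $\gamma\in G(\cU)^s$. Let $\Gamma$ be the division hull of the $\ZZ[F]$-module generated by $\gamma$. If $x\in X\cap\Gamma$, then $(x,\gamma)$ lies in some $Y_0\times\{\gamma\}$ that is optimal for $X\times\{\gamma\}$ and has defect at most $\dim\langle\gamma\rangle$. This forces $Y_0$ to be a component of the fibre of $\langle Y_0\times\{\gamma\}\rangle$ over $\gamma$. So $X\cap\Gamma$ is covered by cosets contained in $X$, which by Theorem A are cut out, up to torsion, by relations $\sum F^{n_j}\varphi_j(x,\gamma)=0$. This is the shape of the theorem of Moosa and Scanlon. Their conclusion in this special case is more precise, as it describes the intersection exactly.
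\end{example}

For cosets the result is uniform (this is the rest of Theorem~\ref{zp}).

\begin{theorem-b}
Suppose $k_0=\cU$, and let $\{V_b\}_{b\in B}$ be an algebraic family of subvarieties of $G$. Then a single $F$-set satisfies the conclusion of Theorem A for all the $V_b$.
\end{theorem-b}

Fix a norm on $\End(G)\otimes\mathbb R$, and let the \emph{size} of a connected subgroup $H$ be the least norm of an endomorphism with image $H$. Theorem A implies that very few subgroups are involved (this is Corollary~\ref{count}).

\begin{theorem-c}
For each $V$ there is an $N$ such that, for $T\geq 2$, only $O((\log T)^N)$ subgroups of size at most $T$ have the form $H_Y$ with $Y$ optimal for $V$.
\end{theorem-c}

Finally, let $G^{[n]}$ be the union of the algebraic subgroups of codimension at least $n$. We have the following form of Pink's conjecture (this is Theorem~\ref{pink}).

\begin{theorem-d}
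Let $X\subseteq G$ be irreducible, and let $\mathbf X$ be the smallest subvariety defined over $\Fp$ that contains $X$. Suppose that
$$\dim\varphi(\mathbf X)\geq\min\{\dim G',\ \dim X+1\}$$
for every surjective homomorphism $\varphi\colon G\to G'$ over $\Fp$. Then $X\cap G^{[\dim X+1]}$ is not Zariski dense in $X$.
\end{theorem-d}

For curves in $\Gm^n$ this is Masser's conjecture (Corollary~\ref{masser}). Our proofs are not effective, and we do not treat semiabelian varieties that are not defined over a finite field.

We end this section with a reduction. Replacing $F$ by a power only makes $F$-sets smaller, so we may enlarge $q$. Over $\Fp$ every extension of an abelian variety by a torus splits up to isogeny. We may therefore fix an isogeny
$$\alpha\colon G\to G_1^{n_1}\times\cdots\times G_h^{n_h}$$
over $\FF_q$, where the $G_i$ are pairwise non-isogenous, each is $\Gm$ or an absolutely simple abelian variety, and all endomorphisms of the $G_i$ are defined over $\FF_q$. Then $D_i=\End(G_i)\otimes\QQ$ is a division algebra in which $F$ is central. By a \emph{product} we mean a finite product of copies of the $G_i$. Every connected subgroup of a product is defined over $\FF_q$ and is a direct factor up to isogeny.

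\section{Frobenius Dimension}

Fix a nonprincipal ultrafilter on $\NN$, and denote ultrapowers by a star. An \emph{internal} object (field, variety, subgroup, and so on) is an ultraproduct of objects of that kind. Without this adjective, algebraic notions have their ordinary meaning. Let $k=\st k_0$, and let $\Omega$ be the ultrapower of an algebraically closed field of infinite transcendence degree over $\cU$.

Tuples are finite, and a point of $G(\Omega)$ is regarded as a tuple by means of an affine chart over $\FF_q$. We write $\acl(E)$ for the algebraic closure of $k(E)$ in $\Omega$, and $\td(x/E)$ for the transcendence degree of $k(E,x)$ over $k(E)$. The internal transcendence degree of $x$ over $k$ is $\td^*(x)$.

For $a\in\st\ZZ$, let $F^a$ be the automorphism $x\mapsto x^{q^a}$ of $\Omega$. It preserves $k$. Put
$$A=\st\ZZ/\ZZ .$$
This is an ordered abelian group, and it is also the quotient of $\st\QQ$ by its finite elements. Thus $a>0$ in $A$ means that $a$ is represented by an infinite positive integer. We use the same letter for a class and a representative. A change of representative is a purely inseparable change of coordinates, which affects neither transcendence degrees nor specialisations. We write $x_a=F^ax$, and $x_U=(x_a)_{a\in U}$ for $U\subseteq A$.

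\begin{definition}
For a tuple $x$, put $P(x)=\acl(x_a:a>0)$ and $d(x)=\td(x/P(x))$.
\end{definition}

A \emph{box} is a set $\{1,\dots,N\}^m$ in a nonzero finitely generated subgroup $\ZZ^m$ of $A$. Estimates on boxes refer to a fixed subgroup and $N\to\infty$.

\begin{lemma}\label{pinsker}
Let $x$ be a tuple.
\begin{itemize}
\item[(a)] $\td(x_U)\geq d(x)|U|$ for all finite $U\subset A$, and $\td(x_U)=d(x)|U|+o(|U|)$ for boxes in any sufficiently large subgroup.
\item[(b)] If $x'\subset\acl(x_A)$, then $d(x')\leq d(x)$.
\item[(c)] The set $\cL(x)=\{h\in\Omega:d(x,h)=d(x)\}$ is an algebraically closed field stable under all $F^a$. Every tuple $x'$ from it satisfies $d(x,x')=d(x)$.
\item[(d)] If $h$ is internally transcendental over $k(x)$, then $d(x,h)=d(x)+1$. In particular $\td^*(x)\leq d(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
Adjoin the $x_a$, $a\in U$, in decreasing order of $a$. Each contributes at least $d(x)$. Choose a finite $S_0\subset A_{>0}$ with $\td(x/x_{S_0})=d(x)$. Then $x_a$ contributes exactly $d(x)$ if $a+S_0\subseteq U$, and this holds for all but $o(|U|)$ elements of a box. This proves (a). In (b), we have $x'_U\subset\acl(x_{U+T})$ for a fixed finite $T$, so (a) applies. By (a) the function $d$ is submodular, and together with (b) this gives (c).

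For (d), note that distinct ordinary monomials in the $h_a$, with the $a$ in distinct classes, are distinct internal powers of $h$. So the $h_a$ are algebraically independent over the internal algebraic closure of $k(x)$, which contains $x_A$. Now use (a).
\end{proof}

Let $x$ be an $n$-tuple, with $d=d(x)$ and $S_0$ as in the last proof. The ideal of $x$ over $k(x_{S_0})$ has height $n-d$. So there are $n-d$ polynomials $f(X_0,X_{S_0})$ over $k$, vanishing at $(x,x_{S_0})$, such that $f(X_0,x_{S_0})=0$ defines a variety of dimension $d$ at $x$. We call $f$ a \emph{defining system} for $x$. By semicontinuity of fibre dimension,
\begin{equation}\label{semi}
\td(x'_0/x'_{S_0})\leq d
\end{equation}
for every zero $(x'_0,x'_{S_0})$ of $f$ that specialises over $k$ to $(x,x_{S_0})$.

The next lemma realises $d$ as the dimension of an internal variety. For a single power of Frobenius, comparisons of this kind are proved in \cite{Hru04,HHYZ}, where valuations are also used.

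\begin{lemma}\label{generic}
Let $y$ be a tuple and $d=d(y)$. There is a tuple $\eta$ that specialises internally to $y$ over $k$, with $\td^*(\eta)=d(\eta)=d$, and a $k$-embedding $\pi\colon\cL(\eta)\to\Omega$ that commutes with all $F^a$ and sends $\eta$ to $y$.
\end{lemma}

\begin{proof}
Let $f$ be a defining system for $y$. Substituting $X^{q^a}$ for $X_a$ gives $n-d$ internal equations over $k$. Let $\eta$ be an internally generic point over $k$ of a component of their zero set through $y$. Then $\td^*(\eta)\geq d$, while $d(\eta)\leq d$ by \eqref{semi}. By Lemma~\ref{pinsker}(d), both are equalities.

Extend the specialisation $\eta\mapsto y$ to an internal place $\pi$ of $\Omega$ with values in $\Omega$, and let $\mathrm{val}$ be its valuation. Being internal, $\pi$ commutes with all $F^a$. It suffices to show that $\mathrm{val}$ is trivial on $\cL(\eta)$. Suppose that $0\neq h\in\cL(\eta)$ and $\mathrm{val}(h)>0$. Choose a $d$-tuple $u\subseteq\eta$ such that $\pi(u)$ is algebraically independent over $P(y)$. Then the residues of the $u_a$, $a\in A$, are algebraically independent over $k$. The values $\mathrm{val}(h_a)=q^a\,\mathrm{val}(h)$ are linearly independent over $\QQ$. Hence all the $u_a$ and $h_a$ are algebraically independent, and $d(u,h)=d+1$. This contradicts Lemma~\ref{pinsker}(b) and (c).
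\end{proof}

We also need to know that a family $(g_a)_{a\in A}$ can be perturbed at finitely many places without disturbing its algebraic relations.

\begin{lemma}\label{local}
For every tuple $g$ there is a finite $T\subset A$, with largest element $0$, such that $\td(g/g_{A\setminus T})=d(g)$.
\end{lemma}

\proof
Let $g$ have length $n$, let $d=d(g)$, and let $f$ be a defining system. Applying $F^a$ to the coefficients and shifting the variables gives a system $f_a$ in $X_a$ and $X_{a+S_0}$. Let $B$ be a box in a group containing $S_0$. In all the systems $f_a$, substitute $g_b$ for $X_b$ whenever $b\notin B$. Only $(n-d)(|B|+o(|B|))$ equations still contain a variable. So a component $Z$ of the solution set through $g_B$ has dimension at least $d|B|-o(|B|)$. It is defined over $\acl(g_{A\setminus B})$.

We claim that $g_B$ is generic in $Z$ over that field. If not, some polynomial $h$ over $k$ vanishes on the family $(g_a)$, but not on the family obtained by replacing $g_B$ with a generic point of $Z$. Let $\Sigma\subset A$ be a finite set containing $B$, the indices occurring in $h$, and the indices occurring in every $f_a$ that involves $X_B$. A large box $U$, in a group containing $\Sigma$ and $S_0$, contains disjoint translates $\Sigma+a_1,\dots,\Sigma+a_N$ with $N\geq c|U|$, for a constant $c>0$.

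Let $g^j$ be the family obtained from $(g_a)$ by replacing $g_{B+a_1},\dots,g_{B+a_j}$ with independent generic points, over $\Omega$, of $F^{a_1}Z,\dots,F^{a_j}Z$. No $f_a$ involves two of the sets $B+a_i$, so $g^j$ solves every $f_a$. It specialises to $g^{j-1}$, and the shift of $h$ by $a_j$ shows that this specialisation is proper on $U$. Hence
$$\td(g^N_U)\geq\td(g_U)+N\geq(d+c)|U|.$$
But \eqref{semi} and the proof of Lemma~\ref{pinsker}(a) give $\td(g^N_U)\leq d|U|+o(|U|)$. This proves the claim.

Thus $\td(g_B/g_{A\setminus B})\geq d|B|-o(|B|)$. Adjoin the $g_a$, $a\in B$, to $g_{A\setminus B}$ in decreasing order. Each contributes at most $d$, so for large $B$ some $g_a$ contributes exactly $d$. Take $T=\{b-a:b\in B,\ b\leq a\}$.
\qed

\section{Models and Levels}\label{models}

Let $E$ be the internal separable closure in $\Omega$ of $k(y)$, for some tuple $y$. Then $[E:FE]=q^{\td^*(y)}$, and
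$$E^+=\bigcap_{n\in\NN}F^nE,\qquad E^-=\bigcup_{n\in\NN}F^{-n}E$$
are algebraically closed fields. If the tuple $x$ is internally algebraic over $E$ and not contained in $k$, there is a largest $a\in\st\ZZ$ with $x\subset F^aE$. Its class $v_E(x)\in A$ is the \emph{level} of $x$. We put $v_E(x)=\infty$ if $x\subset k$. The conditions $v_E\geq a$ and $v_E>a$ define the fields $F^aE^-$ and $F^aE^+$.

\emph{From now on, fix $y$ and $E$ as above, take $d,\eta,\pi$ from Lemma~\ref{generic}, and put $\cL=\cL(\eta)$.} By Lemma~\ref{pinsker}(d), the elements of $\cL$ are internally algebraic over $k(\eta)$, and those of $\pi\cL$ are internally algebraic over $k(y)$. For $x$ in $\cL$ we define
$$\ell(x)=v_E(\pi x).$$

\begin{definition}
A \emph{model} is the internal separable closure $K$ of $k(g)$, where $g$ is a tuple from $\cL$ with $\td^*(g)=d$. We say that $g$ \emph{generates} $K$, and we put
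$$Q_K=\cL\cap K^-,\qquad P_K=\cL\cap K^+ .$$
\end{definition}

We write $K\leq L$ if $K^-\subseteq L^-$, and $K\approx L$ if $K^-=L^-$. The level $v_K$ and the fields $P_K,Q_K$ depend only on $K^-$. If $K\leq L$, let $|L/K|\in A$ be the class of $\log_q[KL:K]$. This is additive in towers, and it vanishes exactly when $K\approx L$.

\begin{lemma}\label{basic}
Let $g$ generate the model $K$, and let $x$ be a tuple from $Q_K$.
\begin{itemize}
\item[(a)] $\td(g/K^+)=\td(g,x/P(g,x))=d$. Hence $x\subset\acl(g,P(g,x))$, and $(g,x)$ is algebraically independent from $K^+$ over $P(g,x)$. Moreover $Q_K=\acl(g,P_K)$ has transcendence degree $d$ over $P_K$.
\item[(b)] $\log_q[K(F^{-n}x):K]=n\cdot\td(x/P_K)+O(1)$ for $n\in\NN$.
\item[(c)] If $\ell(g)\geq0$, then $\ell\geq v_K$ on $\cL$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The tuple $g$ contains an internal separating transcendence basis $u$. The monomials in $u$ with exponents less than $q^n$ are linearly independent over $F^nK$, so $u$ is algebraically independent over $K^+$. As $P(g,x)\subseteq P_K\subseteq K^+$, Lemma~\ref{pinsker} gives
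$$d\leq\td(g/K^+)\leq\td(g/P(g,x))\leq d(g,x)\leq d.$$
All the assertions follow.

(b) We may assume that $x\subset K$. The degree in question is $[(F^nK)(x):F^nK]$. Put $s=\td(x/P_K)=\td(x/K^+)$. Since $F^nK\supseteq K^+(F^nx)$, the degree is at most $[K^+(x):K^+(F^nx)]=q^{ns}$. On the other hand $K=(F^nK)(g,x)$, so
$$[K:(F^nK)(x)]\leq[K^+(g,x):K^+(x,F^ng)]=O(q^{n(d-s)}).$$
As $[K:F^nK]=q^{nd}$, this gives the lower bound.

(c) After applying a power of $F$, it suffices to show that $\ell(x)\geq0$ for $x\in Q_K$. If $b=\ell(x)<0$, then $g$ and $P(g,x)$ lie in the algebraically closed field $\{\ell>b\}$. By (a), so does $x$, which is absurd.
\end{proof}

For a tuple $x$ from $Q_K$ and $a\geq0$ in $A$, put
$$K[x;a]=K(F^{-a}x).$$
This is a model. Up to $\approx$ it depends only on $K^-$, $\acl(x)$ and $a$.

\begin{lemma}\label{push}
Let $x$ be a tuple from $Q_K$, and let $s=\td(x/P_K)$.
\begin{itemize}
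\item[(a)] $|K[x;a]/K|\geq sa$ for all $a\geq0$. There is $\lambda_K(x)\in A_{>0}\cup\{\infty\}$ such that equality holds if and only if $a\leq\lambda_K(x)$.
\item[(b)] Let $0<a\leq\lambda_K(x)$ and $L=K[x;a]$. Then $\td(F^{-a}x/Q_K,P_L)=s$, and $Q_K$ is algebraically independent from $P_L$ over $\acl(P_K,x)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $x\subset K$. For $j\in\st\NN$ put $\phi(j)=\log_q[K(F^{-j}x):K]$. Then
$$\phi(j+1)-\phi(j)=\log_q\big[(F^{j+1}K)(x):(F^{j+1}K)(Fx)\big].$$
This increment is non-decreasing in $j$, since $F^{j+1}K$ decreases. It takes only finitely many values, being a bounded multiple of $\log_qp$. By Lemma~\ref{basic}(b) it equals $s$ for all large finite $j$. Let $\lambda_K(x)$ be the class of the first $j$ for which it exceeds $s$, or $\infty$ if there is none. This proves (a).

In the situation of (b), we have $\phi(a-n)=\phi(a)-sn+O(1)$ for $n\in\NN$. Let $g$ generate $K$. Then $L(F^{-n}g)=F^{-n}\big(K(F^{n-a}x)\big)$, so
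$$\log_q[L(F^{-n}g):L]=nd+\phi(a-n)-\phi(a)=n(d-s)+O(1).$$
By Lemma~\ref{basic}(b), $\td(g/P_L)=d-s$. Since $(g,F^{-a}x)$ generates $L$, it follows that $\td(F^{-a}x/g,P_L)=s$. Finally $\td(g/P_K,x)=d-s$ as well, and $\acl(P_K,x)\subseteq P_L$. As $Q_K=\acl(g,P_K)$, both assertions follow.
\end{proof}

\section{Sparse Endomorphisms and Norms}

\begin{definition}
An internal homomorphism between two of our groups is \emph{sparse} if it is a finite sum $\sum F^{a_j}\varphi_j$, where $a_j\in\st\NN$ and the $\varphi_j$ are ordinary homomorphisms.
\end{definition}

Let $\cR_i$ be the subring of $\st D_i$ generated by $D_i$ and the $F^a$, $a\in\st\ZZ$. Its elements are the sums $\sum F^{a_j}\theta_j$ with $0\neq\theta_j\in D_i$ and the $a_j$ in distinct classes. A nonempty sum of this kind is nonzero, because the last term dominates in an archimedean norm. Let its \emph{order} $\ord$ be the least of the classes $a_j$. The domain $\cR_i$ is finite over the central subring generated over $\QQ$ by the $F^a$. Inverting the nonzero elements of this subring gives a division ring $\cD_i\subset\st D_i$. On it, $\ord$ is a valuation with value group $A$ and residue ring $D_i$.

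A \emph{norm} on a $\cD_i$-vector space $W$ is a map $v\colon W\to A\cup\{\infty\}$, infinite only at $0$, with $v(x+x')\geq\min\{v(x),v(x')\}$ and $v(\theta x)=\ord\theta+v(x)$. Put
$$\gr_vW=\{v\geq0\}/\{v>0\},$$
a $D_i$-vector space. If $e_1,\dots,e_n$ have independent images in $\gr_vW$, then $v(\sum\theta_je_j)=\min\ord\theta_j$. So $\dim\gr_vW\leq\dim W$. A norm on a finite-dimensional space is \emph{split} if equality holds, that is, if there is an orthogonal basis. We use two standard facts, both proved by row and column operations with a pivot of least order:
\begin{itemize}
\item[(N1)] the restriction of a split norm to a subspace is split;
\item[(N2)] two split norms on one space have a common orthogonal basis.
\end{itemize}
For a direct sum $W=\bigoplus W_i$, with $W_i$ a vector space over $D_i$ or over $\cD_i$, we work componentwise and use the weighted dimension $\dim W=\sum_i\dim G_i\cdot\dim W_i$.

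The group $G_i(\Omega)/G_i(k)$ is a vector space over $\st D_i$, hence over $\cD_i$. For $x\in G(\Omega)$, let $M_i(x)$ be the $\cD_i$-span of the $G_i$-coordinates of $\alpha(x)$, and put
$$M(x)=\bigoplus_iM_i(x),\qquad\mu(x)=\dim M(x).$$
The weighted dimension of the corresponding $\st D_i$-spans is the dimension of the smallest internal $k$-coset containing $x$. We denote it by $r(x)$.

\begin{lemma}\label{relation}
Let $x\in G(\Omega)$. There are a product $G'$ of dimension $\dim G-\mu(x)$ and a sparse surjection $\varphi=\varphi_0+\sum_{j\geq1}F^{a_j}\varphi_j\colon G\to G'$, with all $a_j$ infinite and $\varphi_0$ surjective, such that $\varphi(x)\in G'(k)$. Consequently there is a sparse endomorphism of $G$ that maps $x$ into $G(k)$ and has kernel of dimension $\mu(x)$.
\end{lemma}

\begin{proof}
Consider the kernel of $\cD_i^{n_i}\to M_i(x)$. By (N1) it has a basis of vectors of norm $0$ whose residues are independent over $D_i$. Clear denominators using central elements of order $0$, take these vectors as the rows of a matrix, and compose with $\alpha$. The rows remain independent over $\st D_i$, so the resulting map is surjective. For the last assertion, compose with a homomorphism $G'\to G$ with finite kernel.
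\end{proof}

\begin{lemma}
The group $G_i(\cL)/G_i(k)$ is a $\cD_i$-subspace of $G_i(\Omega)/G_i(k)$. The function $\ell$ and the levels $v_K$ of models are norms on it.
\end{lemma}

\begin{proof}
It is clearly stable under $\cR_i$. Suppose that $\theta x=x'\in G_i(\cL)$, with $\theta\in\cR_i$ of order $0$. Then $x\subset\acl(x',P(x))$, so $d(\eta,x',x)\leq d(\eta,x')=d$, and $x\in G_i(\cL)$. The conditions $v\geq a$ and $v>a$ define algebraically closed fields. So nonzero elements of $D_i$ preserve levels, while $F^a$ adds $a$ to them. The norm axioms follow.
\end{proof}

The norm $\ell$ need not be split, and this is the source of our difficulties. Models behave better.

\begin{proposition}\label{split}
If $K$ is a model, then $v_K$ is split on every finite-dimensional subspace $W$ of $G_i(\cL)/G_i(k)$.
\end{proposition}

\begin{proof}
Write $v=v_K$. Choose a basis of $W$ of level at least $0$, and let $W_0$ be its $\cR_i$-span. Replacing $K$ by an equivalent model, choose a generating tuple $g$ that includes this basis. Then $d(g)=d$. Take $T$ from Lemma~\ref{local}, and put $J=\acl(g_{A\setminus T})$. If $x\in W_0$, then $F^bx\in G_i(J)$ for all but finitely many $b\in A$. Also, the quotient $\overline W$ of $W_0$ by the classes of points in $G_i(J)$ is finite-dimensional over $D_i$.

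\emph{If $x\in W_0$ and $v(x)>0$, then $x\in G_i(J)$.} Otherwise, replacing $x$ by $F^bx$ for the largest possible $b\geq0$, we may assume that $x\notin G_i(J)$ but $P(x)\subseteq J$. Let $\epsilon=v(x)>0$. Lemma~\ref{basic}(a), applied to the model $F^\epsilon K$, gives $x\subset\acl(g_\epsilon,P(g_\epsilon,x))$. This field lies in $J$ because $\max T=0$, a contradiction.

\emph{If $x\in W_0$ and $v(x)=0$, then $x\notin G_i(J)$.} By the previous paragraph, $P(g,x)\subseteq J$. Since $\td(g/J)=d=\td(g,x/P(g,x))$, the tuple $(g,x)$ is independent from $J$ over $P(g,x)$. But $x\not\subset P(g,x)$, as $P(g,x)\subseteq K^+$.

Now define
$$\Phi\colon W_0\to\cD_i\otimes_{D_i}\overline W,\qquad\Phi(x)=\sum_{a\in A}F^a\otimes[F^{-a}x].$$
The sum is finite, and its terms do not depend on the representatives of the classes $a$. The map $\Phi$ is $\cR_i$-linear. By the two assertions above, the first nonzero term has $a=v(x)$. So $\Phi$ extends to an isometric embedding of $W$ into $\cD_i\otimes\overline W$ with its standard split norm. Apply (N1).
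\end{proof}

\begin{corollary}\label{best}
Let $W$ be as above, let $K$ and $L$ be models, and let $w\in W$ satisfy $v_K(w)\geq0$. Then $v_L$ attains a maximum on $\{w'\in W:v_K(w'-w)>0\}$.
\end{corollary}

\begin{proof}
Take a common orthogonal basis $(e_j)$ with $v_K(e_j)=0$, and write $w=\sum\theta_je_j$. In every $w'$, the coefficient of $e_j$ has order $0$ whenever $\ord\theta_j=0$. So the maximum is attained by deleting from $w$ the terms with $\ord\theta_j>0$.
\end{proof}

\section{The Leading Terms}

The following inequality is proved by the method of Ax \cite{Ax}, with lengths of Frobenius neighbourhoods in place of tangent spaces. Formal statements of this type in positive characteristic have been studied by Kowalski \cite{Kow}. We give a complete proof of what we need.

\begin{proposition}\label{ax}
Let $G'$ be a product and $x\in G'(E)$. Suppose that $x$ lies in an internal $k$-coset of dimension $r$, but in no proper coset defined over $E^+$. Then
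$$\td(x,y/E^+)\geq\dim G'-r+\td^*(y).$$
\end{proposition}

\begin{proof}
Put $C=E^+$. Let $Z$ be the locus of $(x,y)$ over $C$, let $\kappa=C(x,y)$, and let $z=\dim Z$. Let $H$ be the internal subgroup underlying the given coset. The Frobenius kernels $H[F^n]$, $n\in\NN$, have order $q^{nr}$, so they are ordinary finite group schemes over $k$. The groups $\cG_n=G'[F^n]/H[F^n]$ are the Frobenius kernels of a smooth formal group $\cG$ of dimension $\dim G'-r$. Let $\psi\colon\widehat{G'}\to\cG$ be the quotient map. Differences of points of $Z$ will refer to their $G'$-components.

Let $x^{(n)}$ be the image of $x$ in $G'/H[F^n]$. On $H$ this quotient map is $F^n$, so $x^{(n)}$ is rational over $F^nE$. Hence
$$\kappa_n:=\kappa^{q^n}(x^{(n)})\subseteq\kappa\cap F^nE .$$
Since $\kappa\cdot F^nE=E$, we obtain
\begin{equation}\label{index}
i_n:=[\kappa:\kappa_n]\geq[E:F^nE]=q^{n\td^*(y)}.
\end{equation}

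Let $(\mathcal O,\mathfrak m)$ be the completed local ring of $Z_\Omega$ at $(x,y)$. It is regular of dimension $z$. Put
$$Z_n=\Spec\mathcal O/\mathfrak m^{[q^n]}=\Spec(\Omega\otimes_{\kappa^{q^n}}\kappa).$$
The scheme-theoretic image of $Z_n$ under $\zeta\mapsto\psi(\zeta-x)$ is a subscheme $\Sigma_n\subseteq\cG_n$ with coordinate ring $\Omega\otimes_{\kappa^{q^n}}\kappa_n$. So $\Sigma_n$ is defined over $\kappa_n$, and $Z_n\to\Sigma_n$ is flat of degree $i_n$. The $\Sigma_n$ increase, and for each $j$ the intersections $\Sigma_n\cap\cG_j$ stabilise. Let $\Sigma\subseteq\cG$ be the closed formal subscheme that they define. Each $\Sigma\cap\cG_j$ is defined over $F^nE$ for all large $n$. Therefore \emph{$\Sigma$ is defined over $C$.}

We claim that $\Sigma=\cG$. The scheme of pairs $(\zeta,\zeta')$ of smooth points of $Z$ with the same image under the $q^n$-power relative Frobenius is flat over its first factor. The map $(\zeta,\zeta')\mapsto\psi(\zeta'-\zeta)$ sends its generic fibre into $\Sigma$. As $\Sigma$ is defined over $C$, flatness shows that it sends the whole scheme into $\Sigma$. Applying this to $Z_n\times Z_n$, which is faithfully flat over $\Sigma_n\times\Sigma_n$, we get $\Sigma_n-\Sigma_n\subseteq\Sigma$. So $\Sigma$ is a formal subgroup. Also, for every smooth point $\zeta$, the formal neighbourhood of $\zeta$ in $Z$ is sent into $\Sigma$ by $\psi(\,\cdot-\zeta)$.

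Since $x$ lies in no proper coset over $C$, the sum map $Z^N\to G'$ is dominant for large $N$. Choose a smooth point of $Z^N$ at which it is flat. The induced map of completions is faithfully flat, and after translation its composite with $\psi$ factors through $\Sigma$. This proves the claim.

It follows that $\cG_1\subseteq\Sigma_n$ for all large $n$. Let $\mathfrak a\subset\mathcal O$ be the ideal generated by the pull-back of the maximal ideal of $\cG$. Then $i_n=\len\mathcal O/(\mathfrak a+\mathfrak m^{[q^n]})$. We compute the length of the preimage of $\cG_1$ in $Z_n$ in two ways, using the flatness of $Z_n\to\Sigma_n$ and the flatness of Frobenius on $\mathcal O$:
$$q^{\dim G'-r}\,i_n=\len\mathcal O/(\mathfrak a+\mathfrak m^{[q^{n-1}]})^{[q]}=q^z\,i_{n-1}.$$
Thus $i_n$ is eventually a constant multiple of $q^{n(z-\dim G'+r)}$. Compare with \eqref{index}.
\end{proof}

\section{The Main Inequality}

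\begin{theorem}\label{main}
For every $x\in G(\Omega)$ and every tuple $t$ from $\Omega$,
$$\mu(x)-d(x,t)\leq r(x)-\td^*(x,t).$$
\end{theorem}

We use the notation of Section~\ref{models} with $y=(x,t)$. Write $\eta=(\tilde x,\tilde t)$ and $M=M(\tilde x)$. The embedding $\pi$ identifies $M$ with $M(x)$.

A \emph{point over $M$} is a point $w\in G_w(\cL)$ of some product $G_w$ whose coordinates have their classes in $M$. Elements of $\Hom(G_w,G')\otimes\QQ$ act on such points, modulo $k$-points. The choice of a representative affects neither levels nor algebraic closures. Fix a point $\gamma$ over $M$, with $\ell(\gamma)\geq0$, whose coordinates give a basis of $\gr_\ell M$.

Call a model $K$ \emph{admissible} if $\eta,\gamma\subset Q_K$ and $K$ has a generating tuple $g$ with $\ell(g)\geq0$. The model generated by $(\eta,\gamma)$ is admissible. If $K$ is admissible, then $\ell\geq v_K$ by Lemma~\ref{basic}(c), so there is a natural surjection $\gr_{v_K}M\to\gr_\ell M$. Let $N_K$ be its kernel. By Proposition~\ref{split},
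$$\dim N_K=\mu(x)-\dim G_\gamma=:m,$$
independently of $K$.

Let $\beta$ be a point over $M$ whose coordinates give a basis of $N_K$, and let $W_K\subseteq G_\beta$ be its locus over $P_K$. The independence of the coordinates says that $W_K$ lies in no proper coset. A change of basis alters $W_K$ by isogenies and a translation. So the numbers
$$e(K)=\dim W_K,\qquad\sigma(K)=\dim\operatorname{Stab}(W_K)$$
are well defined.

\begin{proposition}\label{free}
There is an admissible model $K$ with $e(K)=m$.
\end{proposition}

\begin{proof}
Choose an admissible $K$ with $e(K)$ maximal and, subject to this, with $\sigma(K)$ minimal. Suppose that $e(K)<m$. After a change of basis we may write $\beta=(w,u)$ and
$$W_K=B\times G_u,$$
where $B\subsetneq G_w$ has finite stabiliser and lies in no proper coset. Then $\dim G_u=\sigma(K)$, and $s:=\dim B$ is positive.

A \emph{variant} of $w$ is a point $w'\in G_w(\cL)$ over $M$ with $v_K(w'-w)>0$. Its locus over $P_K$ is $B'=B+(w'-w)$. We say that $w'$ \emph{reaches} $a>0$ if
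$$\ell(w')\geq a\qquad\text{and}\qquad|K[w';a]/K|=sa.$$
By Lemma~\ref{push}(a), $w$ reaches some $a>0$. We shall show that there is a largest element of $A$ reached by a variant, and then that there is not.

First suppose that $w'$ reaches $a$, and put $L=K[w';a]$. This model is admissible. The locus of $F^{-a}w'$ over $F^{-a}P_K$ is $F^{-a}B'$, and this field contains $Q_K$ and $P_L$. Comparing dimensions by Lemma~\ref{push}(b), we find that
\begin{equation}\label{locus}
\text{$F^{-a}B'$ is the locus of $F^{-a}w'$ over $\acl(Q_K,P_L)$.}
\end{equation}
In particular, $B'$ is defined over $F^aQ_L$.

\smallskip
\emph{Step 1: there is a largest element reached.}
Let $z\subset P_K$ be a canonical parameter for the set of all translates of $B$. Thus $z$ lies in every algebraically closed field containing $k$ over which some translate is defined, and some translate $B_0$ is defined over $\acl(z)$. Write $B=B_0+\tau$ with $\tau\in G_w(P_K)$, and put
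$$\nu=(w-\tau,\ z).$$
This is a tuple from $Q_K$ with $\td(\nu/P_K)=s>0$. Put
$$a^\sharp=\min\{\ell(\nu),\lambda_K(\nu)\}<\infty,\qquad K^\sharp=K[\nu;a^\sharp].$$
The model $K^\sharp$ is admissible.

Suppose that $w'$ reaches $a$, and let $L=K[w';a]$. As $B'$ is defined over $F^aQ_L$, so are $z$ and $B_0$. Now $B'=B_0+\tau'$, where $\tau'=\tau+w'-w$. Only finitely many translations take $B_0$ to $B'$, so $\tau'$ is rational over $F^aQ_L$. The same is then true of $w-\tau=w'-\tau'$. Hence $F^{-a}\nu\subset Q_L$. It follows that $\ell(\nu)\geq a$ and $K[\nu;a]\leq L$. Since $|K[\nu;a]/K|\geq sa=|L/K|$, we have $K[\nu;a]\approx L$. Therefore
$$a\leq a^\sharp\qquad\text{and}\qquad v_{K^\sharp}(w')\geq a.$$

Apply Corollary~\ref{best} to each coordinate to obtain a variant $w^\flat$ on which $v_{K^\sharp}$ is maximal. Put $b=\min\{a^\sharp,v_{K^\sharp}(w^\flat)\}$. We have just seen that nothing greater than $b$ is reached, so $b>0$. We check that $w^\flat$ reaches $b$.

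First, $\ell(w^\flat)\geq v_{K^\sharp}(w^\flat)\geq b$. Next put $L'=K[(\nu,w^\flat);b]$, so that $L'[F^{-b}\nu;a^\sharp-b]\approx K^\sharp$. Since $P_{L'}\subseteq F^{-b}P_K$, we have $\td(F^{-b}\nu/P_{L'})\geq s$. By Lemma~\ref{push}(a), $|K^\sharp/L'|\geq s(a^\sharp-b)$. As $|K^\sharp/K|=sa^\sharp$, this gives
$$|K[w^\flat;b]/K|\leq|L'/K|\leq sb,$$
and the reverse inequality holds by Lemma~\ref{push}(a).

\smallskip
\emph{Step 2: something larger is reached.}
Put $L=K[w^\flat;b]$. As $\ell(F^{-b}w^\flat)\geq0$ and $\gamma$ gives a basis of $\gr_\ell M$, there is $\theta\in\Hom(G_\gamma,G_w)\otimes\QQ$ such that
$$w_1=F^{-b}w^\flat-\theta\gamma$$
satisfies $\ell(w_1)>0$. Since $\gamma\subset Q_K$, \eqref{locus} shows that the locus $B_1$ of $w_1$ over $\acl(Q_K,P_L)$ is a translate of $F^{-b}B$. The point $u$ is generic in $G_u$ over $\acl(P_K,w)=\acl(P_K,w^\flat)$. By Lemma~\ref{push}(b), it remains generic over $P_L$.

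The coordinates of $(w_1,u)$ are independent in $\gr_{v_L}M$. Indeed, suppose that $\rho_1(w_1)+\rho_2(u)\in G_i(P_L)$ for homomorphisms $\rho_1,\rho_2$. Then $\rho_1$ is constant on $B_1$, so $\rho_1=0$, and then $\rho_2=0$. These coordinates lie in $N_L$, and $\dim N_L=m=\dim G_w+\dim G_u$. So they form a basis, and we may take $W_L$ to be the locus of $(w_1,u)$ over $P_L$. Now
$$e(L)=\dim G_u+\td(w_1/P_L,u)\geq\dim G_u+s=e(K).$$
By the choice of $K$, equality holds. Hence the fibre of $W_L$ over $u$ has dimension $s$, and $B_1$ is one of its components.

Let $\Delta$ be the identity component of the stabiliser of $W_L$. As $B_1$ has finite stabiliser, $\Delta\to G_u$ has finite kernel. But $\dim\Delta=\sigma(L)\geq\sigma(K)=\dim G_u$, again by the choice of $K$. So $\Delta$ is the graph of some $\theta'\in\Hom(G_u,G_w)\otimes\QQ$. The point $w_2=w_1-\theta'u$ therefore satisfies
$$\td(w_2/P_L)=e(L)-\dim\Delta=s,\qquad\ell(w_2)>0.$$
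Put
$$w''=F^bw_2=w^\flat-F^b(\theta\gamma+\theta'u).$$
This is a variant of $w$, since $b>0$. Also $K[w'';b]\approx L$, since $\gamma,u\subset Q_K$. Let $\epsilon=\min\{\ell(w_2),\lambda_L(w_2)\}$, which is positive and not $\infty$. Then $K[w'';b+\epsilon]\approx L[w_2;\epsilon]$, so
$$|K[w'';b+\epsilon]/K|=sb+s\epsilon\qquad\text{and}\qquad\ell(w'')\geq b+\epsilon.$$
Thus $w''$ reaches $b+\epsilon$, contradicting Step 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $K$ as in Proposition~\ref{free}, and let $\beta$ give a basis of $N_K$. Then $\td(\beta/P_K)=m$, and $\pi$ maps $P_K$ and $\beta$ into $E^+$. Since $Q_K$ contains $\beta,\gamma,\eta$,
$$d=\td(Q_K/P_K)\geq m+\td(\gamma,\eta/P_K,\beta)\geq m+\td(\pi\gamma,y/E^+).$$
Replacing $\gamma$ by $F^n\gamma$ for some $n\in\NN$, we may assume that $\pi\gamma\in G_\gamma(E)$. This point lies in no proper coset over $E^+$, because the coordinates of $\gamma$ are independent in $\gr_\ell M$. Its coordinates lie in $M(x)$, so it lies in an internal $k$-coset of dimension at most $r(x)$. Proposition~\ref{ax} now gives
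$$d\geq m+\dim G_\gamma-r(x)+\td^*(y)=\mu(x)-r(x)+\td^*(y).\qedhere$$
\end{proof}

\section{Zilber-Pink for Isotrivial Semiabelian Varieties}

We now return to the statements of Section 2.

\begin{theorem}\label{zp}
Let $V\subseteq G$ be a subvariety. There is an $F$-set $S\subset\End(G)$ such that, for every $Y$ optimal for $V$, the group $H_Y$ is the identity component of $\ker\varphi$ for some $\varphi\in S$. If $k_0=\cU$, then $S$ can be chosen uniformly as $V$ varies in an algebraic family.
\end{theorem}

\begin{proof}
List the elements of $\End(G)$ as $\varphi_1,\varphi_2,\dots$, each occurring infinitely often. If the theorem fails, choose for every $j$ a counterexample $Y_j$ to the assertion for $S(\varphi_1,\dots,\varphi_j)$. In the uniform case, $Y_j$ is optimal for some member of the family. Taking ultraproducts, we get internal varieties $Y\subseteq V$ over $\st\cU$, with $Y$ optimal for $V$, such that $H_Y$ is not the identity component of the kernel of any sparse endomorphism. Moreover, $V$ is defined by finitely many ordinary polynomials with coefficients in $k[t]$, where $t$ is a tuple from $\cU$. In the uniform case $t$ is empty. Let $e$ be the transcendence degree of $t$ over $k_0$, so that $\td^*(t)=e$.

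Let $x$ be an internally generic point of $Y$ over $\st\cU$. Then $r(x)=\dim H_Y$ and $\td^*(x,t)\geq e+\dim Y$. With $d=d(x,t)$, Theorem~\ref{main} gives
\begin{equation}\label{defect}
\mu(x)-(d-e)\leq\dim H_Y-\dim Y=\delta(Y).
\end{equation}
By Lemma~\ref{relation} there is a sparse endomorphism $\varphi$ with $\dim\ker\varphi=\mu(x)$ and $c:=\varphi(x)\in G(k)$.

Apply Lemma~\ref{generic} to $(x,t)$, and let $\mathbf Y$ be the internal locus of $\eta=(\tilde x,\tilde t)$ over $k$. It has dimension $d$ and contains $(x,t)$. Because $\pi$ is an embedding commuting with the $F^a$, the tuple $\eta$ satisfies all ordinary equations over $k$ satisfied by $(x,t)$, and $\varphi(\tilde x)=c$. So $\mathbf Y$ projects into the locus of $t$ over $k_0$, which has dimension $e$, and its fibre over $t$ lies in $V\cap\varphi^{-1}(c)$.

Let $Y'$ be a component of this fibre through $x$. Then $\dim Y'\geq d-e$. As $Y'$ is defined over $\st\cU$, it contains $Y$. Since $\dim\langle Y'\rangle\leq\mu(x)$, \eqref{defect} gives $\delta(Y')\leq\delta(Y)$. By optimality, $Y'=Y$. Now $\dim Y\geq d-e$, and \eqref{defect} gives $\dim H_Y\geq\mu(x)$. But $H_Y\subseteq\ker\varphi$. So $H_Y$ is the identity component of $\ker\varphi$, a contradiction.
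\end{proof}

\begin{corollary}\label{count}
Let $S=S(\varphi_1,\dots,\varphi_N)$ be as in Theorem~\ref{zp}. For $T\geq2$, the number of groups $H_Y$ of size at most $T$, with $Y$ optimal for $V$, is $O((\log T)^N)$.
\end{corollary}

\begin{proof}
Multiplication by $F$ on $\End(G)\otimes\mathbb C$ is semisimple, with eigenvalues of absolute value $q^{1/2}$ or $q$. So $\|F^n\theta\|=O(q^n\|\theta\|)$, and the nonzero elements of $F^n\End(G)$ have norm at least a constant times $q^{n/2}$.

Let $H_Y$ be the image of $\psi$, where $\|\psi\|\leq T$, and the identity component of the kernel of $\varphi=\sum F^{n_j}\varphi_j$. Omit the terms with $n_j=-\infty$, and renumber so that $n_1\leq n_2\leq\cdots$. For a large constant $c$, let $j$ be the first index with
$$n_{j+1}-n_1>2(n_j-n_1)+2\log_qT+c,$$
or the last index if there is none. Put $\theta=\sum_{i\leq j}F^{n_i-n_1}\varphi_i$. Its exponents are $O(\log T)$. As $\varphi\psi=0$, the element $\theta\psi$ is zero or lies in $F^{n_{j+1}-n_1}\End(G)$. Its norm is $O(q^{n_j-n_1}T)$, so it is zero.

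Repeat with the remaining terms. We obtain endomorphisms $\theta$ that vanish on $H_Y$ and whose common kernel lies in $\ker\varphi$. They determine $H_Y$, and there are $O((\log T)^N)$ ways of choosing them.
\end{proof}

\begin{theorem}\label{pink}
Let $X\subseteq G$ be irreducible, with Zariski closure $\mathbf X$ over $\Fp$. Suppose that $\dim\varphi(\mathbf X)\geq\min\{\dim G',\dim X+1\}$ for every surjective homomorphism $\varphi\colon G\to G'$ over $\Fp$. Then $X\cap G^{[\dim X+1]}$ is not Zariski dense in $X$.
\end{theorem}

\begin{proof}
Take $k_0=\Fp$. Let $X$ be defined over $k_0(t)$, of transcendence degree $e$ over $k_0$. Suppose that the intersection is dense. Only countably many subvarieties of $X$ are defined over $k_0(t)$. So there is a point $x\in X(\st\cU)$, generic over $k_0(t)$ in the ordinary sense, with
$$r(x)\leq\dim G-\dim X-1 .$$
Take $\varphi=\varphi_0+\sum F^{a_j}\varphi_j\colon G\to G'$ from Lemma~\ref{relation}. Since $\varphi(x)\in G'(k)$, we have $\varphi_0(x)\subset P(x)$. The transcendence degrees of $(x,t)$ and of $\varphi_0(x)$ over $k_0$ are $e+\dim X$ and $\dim\varphi_0(\mathbf X)$. Therefore
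$$e\leq\td^*(x,t)\leq d(x,t)\leq\td(x,t/\varphi_0(x))\leq e+\dim X-\dim\varphi_0(\mathbf X).$$
In particular $\dim\varphi_0(\mathbf X)\leq\dim X$. The hypothesis then forces $\dim\varphi_0(\mathbf X)=\dim G'=\dim G-\mu(x)$. By Theorem~\ref{main},
$$r(x)\geq\mu(x)-d(x,t)+e\geq\mu(x)-\dim X+\dim\varphi_0(\mathbf X)=\dim G-\dim X,$$
a contradiction.
\end{proof}

\begin{corollary}[Masser's conjecture \cite{Mas}]\label{masser}
Let $n\geq2$, and let $X\subset\Gm^n$ be an irreducible curve over an algebraically closed field of characteristic $p$. Suppose that any two monomials with linearly independent exponent vectors are algebraically independent over $\FF_p$ on $X$. Then only finitely many points of $X$ satisfy two independent multiplicative relations.
\end{corollary}

\begin{proof}
The hypothesis says that $\mathbf X$ dominates every quotient torus of dimension two. So $\dim\varphi(\mathbf X)\geq\min\{\dim G',2\}$ for every quotient $\varphi\colon\Gm^n\to G'$, and Theorem~\ref{pink} applies.
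\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{Some topics in differential algebraic geometry I: analytic subgroups of algebraic groups}, Amer. J. Math. 94 (1972), 1195--1204.

\bibitem{BGM} J. Bell, D. Ghioca and R. Moosa, \emph{Effective isotrivial Mordell-Lang in positive characteristic}, arXiv:2010.08579.

\bibitem{BMZ} E. Bombieri, D. Masser and U. Zannier, \emph{Anomalous subvarieties---structure theorems and applications}, Int. Math. Res. Not. (2007), rnm057.

\bibitem{BM} W. D. Brownawell and D. Masser, \emph{Unlikely intersections for curves in additive groups over positive characteristic}, Proc. Amer. Math. Soc. 145 (2017), 4617--4627.

\bibitem{Der} H. Derksen, \emph{A Skolem-Mahler-Lech theorem in positive characteristic and finite automata}, Invent. Math. 168 (2007), 175--224.

\bibitem{DM} H. Derksen and D. Masser, \emph{Linear equations over multiplicative groups, recurrences, and mixing I}, Proc. London Math. Soc. 104 (2012), 1045--1083.

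\bibitem{Ghi} D. Ghioca, \emph{The isotrivial case in the Mordell-Lang theorem}, Trans. Amer. Math. Soc. 360 (2008), 3839--3856.

\bibitem{GM} D. Ghioca and R. Moosa, \emph{Division points on subvarieties of isotrivial semiabelian varieties}, Int. Math. Res. Not. (2006).

\bibitem{HP} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 813--858.

\bibitem{HHYZ} M. Hils, E. Hrushovski, J. Ye and T. Zou, \emph{Lang-Weil type estimates in finite difference fields}, arXiv:2406.00880.

\bibitem{Hru96} E. Hrushovski, \emph{The Mordell-Lang conjecture for function fields}, J. Amer. Math. Soc. 9 (1996), 667--690.

\bibitem{Hru04} E. Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem{Kir} J. Kirby, \emph{The theory of the exponential differential equations of semiabelian varieties}, Selecta Math. 15 (2009), 445--486.

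\bibitem{Kow} P. Kowalski, \emph{Ax-Schanuel condition in arbitrary characteristic}, arXiv:1402.1951.

\bibitem{LS} D. Lind and K. Schmidt, \emph{Homoclinic points of algebraic $\ZZ^d$-actions}, J. Amer. Math. Soc. 12 (1999), 953--980.

\bibitem{Mas} D. Masser, \emph{Unlikely intersections for curves in multiplicative groups over positive characteristic}, Q. J. Math. 65 (2014), 505--515.

\bibitem{Mau} G. Maurin, \emph{Courbes alg\'ebriques et \'equations multiplicatives}, Math. Ann. 341 (2008), 789--824.

\bibitem{MS} R. Moosa and T. Scanlon, \emph{$F$-structures and integral points on semiabelian varieties over finite fields}, Amer. J. Math. 126 (2004), 473--522; arXiv:math/0205196.

\bibitem{OAI} OpenAI, \emph{The abelian Zilber-Pink conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{Pink} R. Pink, \emph{A common generalization of the conjectures of Andr\'e-Oort, Manin-Mumford, and Mordell-Lang}, preprint, 2005.

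\bibitem{Zil} B. Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. 65 (2002), 27--44.

\end{thebibliography}

\end{document}
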